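\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ex}{\mathrm{e}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{center}
\Large\textbf{Asymptotically harmonic manifolds\\ of negative curvature are symmetric}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent\textbf{Abstract:} We prove that an asymptotically harmonic Cartan-Hadamard manifold with curvature $K\le-a^2<0$ is a rank one symmetric space. No group of isometries is assumed. We first show that every asymptotically harmonic Cartan-Hadamard manifold is harmonic. Then we show that every nonflat, noncompact, simply connected harmonic manifold has a pointed limit which is a real hyperbolic or a Damek-Ricci space; this determines its volume density. Finally, we prove that the manifold is isometric to this limit whenever the limit is symmetric. In particular, the Lichnerowicz conjecture holds in dimensions $6$, $8$, $9$ and $10$.}

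\section*{Introduction}

A Riemannian manifold is {\em harmonic} when its volume density in polar coordinates is a function $\theta(r)$ of the radius alone. Flat spaces and rank one symmetric spaces (ROSS) are harmonic, and the Lichnerowicz conjecture predicted that there are no other simply connected examples. This is true in the compact case \cite{Sz} and up to dimension $5$ (cf. \cite{Ni}), but E.~Damek and F.~Ricci found nonsymmetric examples, the first one in dimension $7$ \cite{DR}. J.~Heber showed that these complete the list of homogeneous examples \cite{He}. Much less is known about a general noncompact harmonic manifold. Its density is an exponential polynomial \cite{Ni}, it is flat if its volume growth is subexponential \cite{RS,Ni}, and purely exponential growth is equivalent to Gromov hyperbolicity \cite{Kn}.

Following F.~Ledrappier \cite{Le}, a Cartan-Hadamard manifold is called {\em asymptotically harmonic} when all its horospheres have the same constant mean curvature. If it is negatively curved and has a compact quotient, it is a ROSS by \cite{FL,BFL,BCG}. Without compact quotients, a classification is known in dimension $3$ \cite{HKS,SS} and for homogeneous Einstein spaces \cite{He}. P.~Castillon and A.~Sambusetti studied the general case under the bound $K_M\le-a^2<0$. They proved that asymptotic harmonicity amounts to a uniform equivalence $\theta(u,r)\sim\tau(u)\ex^{Er}$, and that $\tau$ is constant if $\nabla R$ is bounded \cite{CS}. G.~Knieper and N.~Peyerimhoff extended the last statement to manifolds without conjugate points, with $R$ and $\nabla R$ bounded \cite{KP}. Whether asymptotic harmonicity implies harmonicity is listed as open in \cite{KPP}.

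The purpose of this paper is to classify the spaces studied in \cite{CS}: {\em an asymptotically harmonic Cartan-Hadamard manifold with $K_M\le-a^2<0$ is a ROSS} ({\em Theorem \ref{thm_main}}). Each of the three steps of the proof holds in greater generality. In \S3 we show that all asymptotically harmonic Cartan-Hadamard manifolds are harmonic ({\em Theorem \ref{thm_harmonic}}). In \S4 we consider any nonflat, noncompact, simply connected harmonic manifold, with no curvature assumption. We show that it has a homogeneous pointed limit, so that after rescaling $\theta(r)=\sinh^nr\cosh^qr$ ({\em Theorem \ref{thm_density}}). The asymptotic formula of \cite{CS} is thus replaced by an exact one, valid as soon as $K_M\le0$. In \S5 we show that a harmonic manifold with a symmetric limit is symmetric ({\em Theorem \ref{thm_rigidity}}). This also proves the Lichnerowicz conjecture in every dimension in which the examples of Damek and Ricci do not disprove it ({\em Corollary \ref{cor_dim}}).

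Two questions are not settled here. We do not prove that a harmonic manifold whose limit is a nonsymmetric Damek-Ricci space is homogeneous. Nor do we treat asymptotically harmonic manifolds which are only assumed to have no conjugate points.

Our tools are the wave equation in \S3, the analytic continuation of Jacobi tensors in \S4, and the first three Ledger identities in \S5. Section 1 collects the known results we rely on, and section 2 contains the estimates on horospheres needed in \S3.

\section{Notations}

All manifolds are complete, simply connected and of dimension $N=n+1\ge2$. A {\em CH-manifold} is one with sectional curvature $K_M\le0$. We write $\Delta=\mathrm{div}\,\nabla$. For $v\in SM$, $\gamma_v$ is the geodesic with initial velocity $v$, and $R_v$ is the Jacobi operator. Given an origin $o$, we put $r=d(o,\cdot)$ and write the volume form as $\theta(v,r)\,dv\,dr$, with $v\in S_oM$.

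\subsubsection*{Asymptotically harmonic manifolds}

On a CH-manifold, let $b_v=\lim_{t\to\infty}(d(\cdot,\gamma_v(t))-t)$, and let $A(v)\ge0$ be the Hessian of $b_v$ on $v^\perp$; it is continuous in $v$. Asymptotic harmonicity means that $\Delta b_v=H$ for a constant $H$ independent of $v$. The functions $b_v$ are then smooth. We set
$$\rho=H/2,\qquad \LL=-\Delta-\rho^2 .$$
Then $\LL\,\ex^{-(\rho+\mu)b_v}=-\mu^2\ex^{-(\rho+\mu)b_v}$ for all $\mu\in\C$, and the case $\mu=0$ shows that $\LL\ge0$.

Along a geodesic $\gamma$, put $A_\pm=A(\pm\dot\gamma)$ and $D=A_++A_-$. Both $A_-$ and $-A_+$ solve the Riccati equation $U'+U^2+R_{\dot\gamma}=0$. A normal Jacobi field is {\em stable}, i.e. bounded for $t\ge0$, if and only if $J'=-A_+J$. The kernel of $D$ is spanned by the parallel normal Jacobi fields. The trace of the Riccati equation reads $\Ric(v,v)=-|A(v)|^2$, whence
\begin{equation}\label{eq_pinch}
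-H^2\le K_M\le0 .
\end{equation}
We shall use the following theorem of \cite{KP}: {\em if $R$ and $\nabla R$ are bounded, then $\det D$ is constant on $SM$}.

\subsubsection*{Harmonic manifolds}

A noncompact harmonic manifold has no conjugate points, is Einstein and real analytic, and has bounded curvature; its density $\theta(r)$ does not depend on the origin (cf. \cite{Be}, chapter 6, and \cite{He}). By elliptic regularity all the tensors $\nabla^kR$ are bounded. We also need the following results.
\begin{itemize}
\item[(a)] $\theta$ solves a linear differential equation with constant coefficients \cite{Ni}. In particular it is an entire function, with $\theta(-r)=(-1)^n\theta(r)$.
\item[(b)] A Riemannian manifold whose scalar Weyl invariants (the complete contractions of products of the $\nabla^kR$) are constant is locally homogeneous \cite{PTV}. It is therefore homogeneous if it is complete and simply connected.
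\item[(c)] A noncompact, nonflat, homogeneous harmonic manifold is, up to scaling, a real hyperbolic space or a Damek-Ricci space \cite{He}. We normalize these spaces so that $\theta=\sinh^nr\cosh^qr$. Here $q=0$ in the first case, and $q\ge1$ is the dimension of the center of the Heisenberg type group in the second.
\item[(d)] A Damek-Ricci space of negative curvature is symmetric \cite{Do}.
\end{itemize}

\section{Convexity of horospheres}

In this section and the next one, $M$ is an asymptotically harmonic CH-manifold. If $H=0$ it is flat by (\ref{eq_pinch}), so we assume $H>0$.

\subsubsection*{Uniform convexity}

When $K_M\le-a^2$, the next statement is the usual comparison theorem.

\begin{prop}\label{prop_convex}
There exists $a>0$ such that $A(v)\ge a\,\id$ for all $v\in SM$.
\end{prop}

\begin{proof}
{\em Decay of stable fields.} Along a geodesic, $D'=A_+^2-A_-^2=\frac12(DE+ED)$, where $E=A_+-A_-$ is traceless and vanishes on $\ker D$. As in \cite{HKS}, it follows that the product $\delta$ of the nonzero eigenvalues of $D$ is constant. Since $D\le2H$, these eigenvalues are at least $c=\delta/(2H)^{\mathrm{rank}\,D-1}$. A stable field satisfies $\la DJ,J\ra'=-|DJ|^2\le-c\la DJ,J\ra$. Hence, if $J\perp\ker D$,
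\begin{equation}\label{eq_decay}
|J(t)|^2\le (2H/c)\,\ex^{-ct}|J(0)|^2\qquad(t\ge0).
\end{equation}

{\em $D$ is invertible somewhere.} Suppose that the minimum $k$ of $\dim\ker D$ is positive. On the open set where it is attained, $\ker D(v)$ depends smoothly on $v$, and $F(v)=\exp(\R v\oplus\ker D(v))$ is a totally geodesic flat of dimension $k+1$ (\cite{BBE}, \S2). Fix such a $v$, and identify $F=F(v)$ with its tangent space. Let $J$ be a stable field along $\gamma_v$ normal to $F$. Varying the flat together with $v$, and taking the normal part of the variation field, we extend $J$ to a normal field on $F$ which is a Jacobi field along every line.

The function $|J|$ is convex on $F$, so it is bounded on all rays parallel to $\gamma_v$. By (\ref{eq_decay}) it decays exponentially, uniformly on the rays close to $\gamma_v$. The Jacobi equation in the directions $w\perp v$ of $F$ then gives $|J(tv+w)|\le C\ex^{-c't+H|w|}$ with $c'>0$. So $J$ is stable in every direction $v'$ of $F$ close to $v$, that is $\nabla_{v'}J=-A(v')J$ at the origin. Now $J(0)$ is an arbitrary normal vector, and $A(v')$ vanishes on vectors tangent to $F$. Therefore $H=\tr A(v')$ is a linear function of $v'$ on an open subset of a $k$-sphere, which forces $H=0$. (A linearity argument of this kind is used in \cite{He} for solvmanifolds.)

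{\em $\nabla R$ is bounded.} By (\ref{eq_pinch}) and \cite{JK}, every point is the center of a harmonic chart of fixed radius, in which the metric is uniformly bounded in $C^{1,\alpha}$. Assume a uniform $C^{j,\alpha}$ bound, $j\ge1$. The Schauder estimates for $\Delta b_v=H$ bound $\Ric(\nabla b_v,\nabla b_v)=-|\hess b_v|^2$ in $C^{j-1,\alpha}$. Take for $v$ the vectors $e_i$ and $(e_i+e_l)/\sqrt2$, $i<l$, built from an orthonormal basis at the center. This bounds $\Ric$ in $C^{j-1,\alpha}$, hence the metric in $C^{j+1,\alpha}$, on a smaller ball of fixed radius. Two such steps bound $\nabla R$.

By \cite{KP}, $\det D$ is thus a positive constant. So (\ref{eq_decay}) provides $T$ such that $|J(T)|\le\frac12|J(0)|$ for all stable fields. As $|J|$ is convex, $A\ge1/(2T)$.
\end{proof}

\begin{lem}\label{lem_est}
Let $o\in M$, $v,w\in S_oM$ and $y=\gamma_w(r)$.
\begin{enumerate}
\item[(i)] $0\le\Delta r-H\le C\ex^{-2ar}$ for $r\ge1$, with $C$ independent of $o$. Hence $\theta(w,r)\ex^{-Hr}$ converges uniformly to a positive continuous function $\tau(w)$.
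\item[(ii)] $\ex^{ab_v(y)}\ge\cosh ar-\la v,w\ra\sinh ar$. If $\la v,w\ra\le0$, then $b_v(y)\ge0$ and $\la\nabla b_v,\nabla r\ra\ge\tanh ar$ at $y$.
\item[(iii)] $|\nabla b_v-\nabla b_{-v}|\ge2\ex^{-Hr}$ at $y$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Along $\gamma_w$, the operator $V=\hess r-A_-$ is nonnegative and satisfies $V'=-V^2-A_-V-VA_-$. So $(\tr V)'\le-2a\tr V$, and $\tr V$ is bounded at $r=1$ by (\ref{eq_pinch}). (For $K_M\le-a^2$ this estimate is in \cite{CS}.)

(ii) The function $\beta=b_v\circ\gamma_w$ satisfies $\beta(0)=0$, $\beta'(0)=-\la v,w\ra$ and $\beta''\ge a(1-\beta'^2)$, that is $(\ex^{a\beta})''\ge a^2\ex^{a\beta}$. Integrate these inequalities.

(iii) Let $\alpha_T$ be the angle at $y$ between $\gamma_v(T)$ and $\gamma_v(-T)$. These points are at distance at most $T+r$ from $y$. By Toponogov's theorem,
$$\cosh2HT\le\cosh2Hr+2\sinh^2(H(T+r))\sin^2(\alpha_T/2).$$
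Let $T\to\infty$.
\end{proof}

\subsubsection*{Green functions and the Poisson kernel}

From now on $o$ is fixed and $v$ ranges over $S_oM$. Let $G_\mu$ be the kernel of $(\LL+\mu^2)^{-1}$. The next two lemmas belong to the theory of \cite{An}; in our setting they have short proofs.

\begin{lem}\label{lem_green}
Let $\mu>\rho$ and $s=\rho+\mu$. For $d(x,y)\ge1$, the function $\ex^{sd(x,y)}G_\mu(x,y)$ lies between two positive constants. Moreover $G_\mu(\cdot,\gamma_v(r))/G_\mu(o,\gamma_v(r))\to\ex^{-sb_v}$ locally uniformly as $r\to\infty$.
\end{lem}

\begin{proof}
By heat kernel comparison, $G_\mu$ lies between the Green functions of $-\Delta+\mu^2-\rho^2$ in constant curvature $-H^2$ and $0$. We have
$$(\LL+\mu^2)\ex^{-\sigma r}=\bigl(\mu^2-(\sigma-\rho)^2+\sigma(\Delta r-H)\bigr)\ex^{-\sigma r}.$$
So $\ex^{-sr}$ is a supersolution, and $\ex^{-sr}+\ex^{-(s+a)r}$ is a subsolution outside a ball of fixed radius. The first claim follows from the maximum principle.

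Consequently, a Martin function $\mathcal K=\lim G_\mu(\cdot,y_j)/G_\mu(o,y_j)$ is comparable, with uniform constants, to $\ex^{-sb_w}$, where $w$ is a limit direction of the $y_j$. Thus $\ex^{-sr}\mathcal K(\gamma_v(r))$ is uniformly bounded, and by Lemma \ref{lem_est}(ii) it tends to $0$ if $w\ne v$. By the Martin representation theorem, $\ex^{-sb_v}$ is an average of minimal Martin functions, and $\ex^{-sr}\ex^{-sb_v(\gamma_v(r))}=1$. By dominated convergence, some minimal function is comparable to $\ex^{-sb_v}$. So all positive solutions comparable to $\ex^{-sb_v}$ are proportional to it, which gives the second claim.
\end{proof}

\begin{lem}\label{lem_poisson}
There is at most one probability measure $\nu$ on $S_oM$ such that $\int\ex^{-Hb_v(x)}d\nu(v)=1$ for all $x\in M$.
\end{lem}

\begin{proof}
For $\phi$ continuous, $\int\phi(v)\ex^{-Hb_v}d\nu(v)$ is a harmonic function. By Lemma \ref{lem_est}(ii), its value at $\gamma_w(r)$ tends to $\phi(w)$, uniformly in $w$. By the maximum principle, its value $\int\phi\,d\nu$ at $o$ is determined by $\phi$.
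\end{proof}

\section{From asymptotic harmonicity to harmonicity}

\begin{thm}\label{thm_harmonic}
Every asymptotically harmonic CH-manifold is harmonic.
\end{thm}

We first show that the functions $\ex^{-(\rho+i\lambda)b_v}$ give the spectral decomposition of $\LL$, with a weight that splits as a product in $\lambda$ and $v$. The mean value property will then follow from the finite propagation speed of waves.

\subsection{The radiation field}

For a real function $f\in C_c^\infty(M)$, let $u=u_f=\cos(t\sqrt\LL)f$ and $\psi=\partial_tu+\rho u$. At each time these functions are smooth and compactly supported, and their $L^2$ norms are bounded. The following estimate is in the spirit of the weighted energy method of \cite{DaRo}. Because $\Delta b$ is constant, it has no error term.

\begin{lem}\label{lem_energy}
For every Busemann function $b$, the integral $\int_M\ex^{a(t+b)}|\nabla u+\psi\nabla b|^2$ is nonincreasing in $t$.
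\end{lem}

\begin{proof}
In horospherical coordinates $(b,z)$, the metric is $db^2+g_b$ and the volume form is $\ex^{Hb}db\,dz$. Let $\nabla'$ and $\Delta'$ be the gradient and Laplacian of $g_b$; note that $\Delta'$ is symmetric with respect to $dz$. Put $\phi=\ex^{\rho b}u$, $T=\partial_t+\partial_b$ and $\omega=\ex^{a(t+b)}$. The wave equation becomes $(\partial_t-\partial_b)T\phi=\Delta'\phi$, and our integral is $\int\omega\,((T\phi)^2+|\nabla'\phi|^2)\,db\,dz$. Since $b$-derivatives integrate to zero,
\begin{align*}
\frac d{dt}\int\omega(T\phi)^2&=\int(\partial_t-\partial_b)\bigl(\omega(T\phi)^2\bigr)=-2\int\omega\la\nabla'T\phi,\nabla'\phi\ra,\\
\frac d{dt}\int\omega|\nabla'\phi|^2&=\int T\bigl(\omega|\nabla'\phi|^2\bigr)\\
&=2\int\omega\Bigl(\la\nabla'T\phi,\nabla'\phi\ra+a|\nabla'\phi|^2-\hess b(\nabla'\phi,\nabla'\phi)\Bigr).
\end{align*}
The sum is nonpositive by Proposition \ref{prop_convex}.
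\end{proof}

Let $\chi$ be a smooth function, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. We define an element of $\mathcal H=L^2(\R\times S_oM,\,dp\,\tau(v)dv)$ by
$$w_{f,t}(p,v)=\chi(r)\,\ex^{\rho r}u_f(t,\gamma_v(r)),\qquad r=t-p .$$
Its limit is the radiation field in the sense of Friedlander \cite{Fr}.

\begin{prop}\label{prop_rad}
As $t\to\infty$, $w_{f,t}$ converges exponentially fast in $\mathcal H$ to some $w_f$. For all $f,g$ and all $\sigma\in\R$,
\begin{equation}\label{eq_rad}
\la\cos(\sigma\sqrt\LL)f,g\ra=2\iint w_f(p+\sigma,v)\,w_g(p,v)\,dp\,\tau(v)dv .
\end{equation}
\end{prop}

\begin{proof}
Fix $v_0\in S_oM$, and put $b_\pm=b_{\pm v_0}$ and $Z_\pm=\nabla u+\psi\nabla b_\pm$. By Lemma \ref{lem_energy}, $\int\ex^{ab_\pm}|Z_\pm|^2\le C\ex^{-at}$. We have $b_\pm\ge-r$ and $Z_+-Z_-=\psi(\nabla b_+-\nabla b_-)$. So Lemma \ref{lem_est}(iii) gives
$$\|\psi\|_{L^2(B_o(R))}\le C\ex^{(H+a/2)R-at/2}.$$
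Take for $R$ a small multiple of $t$. We find that, for every $\delta>0$, $\|\ex^{-\delta r}\psi\|$ decays exponentially in $t$. Integrating $\partial_tu+\rho u=\psi$, we get the same for $\|\ex^{-\delta r}u\|$.

By Lemma \ref{lem_est}(ii), at each point one of the two signs satisfies both $b_\pm\ge0$ and $|\psi+\partial_ru|\le|Z_\pm|+2\ex^{-2ar}|\psi|$. Hence $\|\psi+\partial_ru\|$ decays exponentially. Since
$$\partial_tw_{f,t}=\ex^{\rho r}\bigl(\chi\,(\psi+\partial_ru)+\chi'u\bigr),$$
the convergence follows from Lemma \ref{lem_est}(i).

Finally, $2\la u_f(t+\sigma),u_g(t)\ra=\la u_f(\sigma),g\ra+\la u_f(2t+\sigma),g\ra$. Let $t\to\infty$. As $u_f$ and $u_g$ tend to $0$ in $L^2_{loc}$ and $\theta\ex^{-Hr}\to\tau$, we obtain (\ref{eq_rad}).
\end{proof}

\subsection{The Plancherel formula}

Put $\hat f(\mu,v)=\int_Mf\,\ex^{-(\rho+\mu)b_v}$, an entire function of $\mu$.

\begin{prop}\label{prop_planch}
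There exist a probability measure $\nu$ on $S_oM$ and a function $m\ge0$ on $\R$ such that
\begin{equation}\label{eq_planch}
\la\cos(\sigma\sqrt\LL)f,g\ra=\iint\ex^{i\lambda\sigma}\hat f(i\lambda,v)\,\overline{\hat g(i\lambda,v)}\,d\nu(v)\,m(\lambda)d\lambda .
\end{equation}
Moreover, $\varphi_\lambda=\int\ex^{-(\rho+i\lambda)b_v}d\nu(v)$ is even in $\lambda$.
\end{prop}

\begin{proof}
If $f$ is supported in $B_o(R)$, then $w_{f,t}$ and $w_f$ vanish for $p<-R$. Let $\tilde w_f(\mu,v)=\int\ex^{-\mu p}w_f(p,v)dp$. For $\mu>\rho$ and $r$ large, the formula $\int_0^\infty\ex^{-\mu t}u_f\,dt=\mu G_\mu f$ gives
\begin{equation}\label{eq_laplace}
\int\ex^{-\mu p}w_{f,r+p}(p,v)\,dp=\mu\,\ex^{(\rho+\mu)r}(G_\mu f)(\gamma_v(r)).
\end{equation}
The mean of the left-hand side over $r\in[T,T+1]$ tends to $\tilde w_f(\mu,\cdot)$ in $L^2(S_oM)$, since the square of the error is at most $C\int_{T-R}^\infty\|w_{f,t}-w_f\|^2dt$. By Lemma \ref{lem_green}, the right-hand side of (\ref{eq_laplace}) is $\hat f(\mu,v)+o(1)$ times a bounded factor which does not depend on $f$. Therefore $\tilde w_f\,\hat g=\tilde w_g\,\hat f$ for almost every $v$. This identity extends analytically to $\mathrm{Re}\,\mu>0$, and then to almost every imaginary $\mu$.

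Fix $f_0\ge0$, $f_0\ne0$. Then $\hat f_0(\cdot,v)$ has isolated zeros, and $\tilde w_f=c\hat f$ for all $f$, with $c=\tilde w_{f_0}/\hat f_0$. Plancherel's theorem in the variable $p$ turns (\ref{eq_rad}) into (\ref{eq_planch}), with $m(\lambda)d\nu$ replaced by
$$d\nu_\lambda=\pi^{-1}|c(i\lambda,v)|^2\tau(v)dv .$$
The mass $m(\lambda)$ of $\nu_\lambda$ is locally integrable, as one sees by taking $\sigma=0$ and $f=g\ge0$ supported close to $o$.

Now the left-hand side of (\ref{eq_planch}) is symmetric in $f$ and $g$. By uniqueness of Fourier transforms, applied to a countable dense family of pairs $(f,g)$, the kernel
$$k_\lambda(x,y)=\int\ex^{-(\rho+i\lambda)b_v(x)-(\rho-i\lambda)b_v(y)}d\nu_\lambda(v)$$
is symmetric for almost every $\lambda$. So $\nabla_xk_\lambda=\nabla_yk_\lambda$ on the diagonal, which reads $\lambda\int\ex^{-Hb_v}\nabla b_v\,d\nu_\lambda=0$. In other words, $\int\ex^{-Hb_v}d\nu_\lambda$ is constant on $M$. By Lemma \ref{lem_poisson}, $\nu_\lambda=m(\lambda)\nu$ with $\nu$ independent of $\lambda$. Finally, $k_\lambda(x,o)=k_\lambda(o,x)$ gives $\varphi_\lambda=\varphi_{-\lambda}$ for $\lambda$ in a set of positive measure, hence for all $\lambda$.
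\end{proof}

\subsection{The mean value property}

\begin{proof}[Proof of Theorem \ref{thm_harmonic}]
Let $F$ be the Fourier transform of a real even function in $C_c^\infty(-R,R)$, and let $k_F=F(\sqrt\LL)\delta_o$. By finite propagation speed, $k_F$ is a smooth function supported in $B_o(R)$. For every harmonic function $h$ on this ball,
\begin{equation}\label{eq_kF}
\int k_F\,h=F(i\rho)\,h(o),\qquad\text{and}\qquad\|k_F\|^2=\int F^2m\,d\lambda .
\end{equation}
The first equality holds because $\cosh(\rho t)h$ solves the wave equation. For the second, integrate (\ref{eq_planch}) in $\sigma$ to express $\|F(\sqrt\LL)f\|^2$, and let $f\ge0$ concentrate to $\delta_o$. Then $\hat f(i\lambda,v)\to1$ boundedly. Fatou's lemma shows that $F^2m$ is integrable, and dominated convergence applies.

Fix $R>0$, and let $V=\Vol B_o(R)$ and $\Phi(\lambda)=\int_{B_o(R)}\varphi_\lambda$. Since $|b_v|\le R$ on the ball, $\Phi$ is the Fourier transform of an even measure carried by $[-R,R]$. Also $\Phi(i\rho)=V$. Apply (\ref{eq_planch}) with $\sigma=0$ to smooth approximations of the indicator function of the ball. With Fatou's lemma and the Cauchy-Schwarz inequality for $\nu$, this gives $\int\Phi^2m\,d\lambda\le V$.

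Let $F_\varepsilon$ be the product of $\Phi$ by the Fourier transform of an even probability density in $C_c^\infty(-\varepsilon,\varepsilon)$. By (\ref{eq_kF}), $\|k_{F_\varepsilon}\|^2\le V$ and $\int k_{F_\varepsilon}=F_\varepsilon(i\rho)\to V$. As $k_{F_\varepsilon}$ is supported in $B_o(R+\varepsilon)$,
$$\|k_{F_\varepsilon}-\mathbf 1_{B_o(R+\varepsilon)}\|^2\le V-2F_\varepsilon(i\rho)+\Vol B_o(R+\varepsilon)\longrightarrow0 .$$
By (\ref{eq_kF}) again, $\int_{B_o(R)}(h-h(o))=0$ whenever $h$ is harmonic near the closed ball.

It is classical that this implies harmonicity. Indeed, let $h$ be the harmonic extension of any smooth function on a sphere $S_o(R_0)$. Differentiating once and twice in $R$, and letting $R\to R_0$, we find that $h-h(o)$ is orthogonal on $S_o(R_0)$ to both $1$ and $\Delta r$. So $\Delta r$ is constant on $S_o(R_0)$. The point $o$ and the radius $R_0$ were arbitrary.
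\end{proof}

\section{The volume form of harmonic manifolds}

In this section $M$ is a noncompact, nonflat harmonic manifold. No sign is assumed for its curvature.

\begin{thm}\label{thm_density}
After rescaling the metric, there exist points $x_j\in M$ such that $(M,x_j)$ converges smoothly to a real hyperbolic space or a Damek-Ricci space $M_\infty$. The density of $M$ is that of $M_\infty$:
$$\theta(r)=\sinh^nr\,\cosh^qr .$$
Moreover $K_M\ge-4$, and $K_M\ge-1$ if $q=0$.
\end{thm}

In particular the volume growth of $M$ is purely exponential, so $M$ is Gromov hyperbolic by \cite{Kn}. We shall show that the metric of $M$ is semialgebraic in suitable coordinates, and then take a limit at a generic point at infinity. We refer to \cite{BCR} for the basic properties of semialgebraic sets.

\subsection{Jacobi tensors are algebraic}

For $v\in S_oM$, let $Y,Z$ be the Jacobi tensors along $\gamma_v$, written in a parallel frame, with $Y(0)=Z'(0)=0$ and $Y'(0)=Z(0)=\id$. The endomorphism $X(v,t)=Y(t)^{-1}Z(t)$ of $v^\perp$ is symmetric; we extend it by $Xv=0$. On $v^\perp$ we have $X'=-(Y^TY)^{-1}$. So in polar coordinates the metric is
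\begin{equation}\label{eq_metric}
dr^2+\la(-X'(v,r))^{-1}\,\cdot\,,\,\cdot\,\ra .
\end{equation}
The Jacobi tensor which vanishes at $s$ with derivative $\id$ is $Y(t)(X(s)-X(t))Y(s)^T$. By harmonicity its determinant is $\theta(t-s)$, so
\begin{equation}\label{eq_det}
\det(X(s)-X(t))=\frac{\theta(t-s)}{\theta(s)\theta(t)},\qquad
\det(Z(t)-Y(t)X(s))=\frac{\theta(s-t)}{\theta(s)} .
\end{equation}
Differentiating the second identity at $t=0$ gives $\tr X=\theta'/\theta$.

Let $d$ be the order of the differential equation of $\theta$, and $\mathbf e=(\theta,\theta',\dots,\theta^{(d-1)})$. Let $S_o^\C$ be the complex quadric $\la v,v\ra=1$ in $T_oM\otimes\C$.

\begin{lem}\label{lem_alg}
There is a semialgebraic map $\mathcal X$ such that $X(v,r)=\mathcal X(v,\mathbf e(r))$ for all $v\in S_oM$ and $r>0$. Consequently, $X$ continues analytically along all paths of $S_o^\C\times\C$ which avoid the zeros of some nonzero holomorphic function. Likewise, for each fixed $v\in S_oM$, $X(v,\cdot)$ continues along all paths of $\C$ which avoid some closed discrete set.
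\end{lem}

\begin{proof}
Consider the following condition on a real symmetric endomorphism $\Xi$ with $\Xi v=0$:
$$\theta(r)\det(Z(t)-Y(t)\Xi)=\theta(r-t)\quad\text{for all }t .$$
Its only solution is $X(v,r)$. Indeed, $Z-Y\Xi$ is a real Lagrangian Jacobi tensor, so its corank at $t=r$ equals the vanishing order of its determinant, which is $n$.

Now expand the condition in powers of $t$. The Taylor coefficients of $Y$ and $Z$ are polynomials in $v$, and those of $\theta(r-t)$ are linear forms in $\mathbf e(r)$. We get a family of polynomial equations in $(v,\mathbf e,\Xi)$, which defines a real algebraic set. Over the semialgebraic set of those $(v,\mathbf e)$ whose fiber is a single point, it is the graph of the required map $\mathcal X$.

Let $\xi$ be an entry of $\mathcal X$. Its domain is a finite union of pieces, on each of which $\xi$ is a root of a polynomial $P(v,\mathbf e,\cdot)$ whose leading coefficient does not vanish there. One piece contains $(v,\mathbf e(r))$ for a set of $(v,r)$ of positive measure. By analyticity, the corresponding equation holds for all $(v,r)$. So the entries of $X$ are algebraic over the ring of holomorphic functions on $S_o^\C\times\C$. They continue analytically outside the zeros of the leading coefficients and discriminants of their minimal polynomials. The same argument applies with $v$ fixed.
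\end{proof}

\subsection{A lower bound for the curvature}

Let $r_0\in(0,\infty]$ be the first positive zero of $y\mapsto\theta(iy)$. Put $\kappa=\pi/r_0$ and $\Sigma=\{0<\im t<r_0/2\}$. The single-valuedness argument below is a form of Calabi's rigidity \cite{Ca}. The way the curvature bound follows from it is due to Lempert and Sz\H{o}ke \cite{LS}.

\begin{prop}\label{prop_strip}
For every $v\in SM$, $X(v,\cdot)$ extends holomorphically to $\Sigma$, with negative definite imaginary part. Moreover $K_M\ge-\kappa^2$, and $r_0$ is finite.
\end{prop}

\begin{proof}
Let $E\subset\C$ be a closed discrete set, invariant under conjugation, which contains the zeros of $\theta$ and the exceptional set of Lemma \ref{lem_alg}. Starting from a positive real point outside $E$, continue $X$ along two paths in $\Sigma\setminus E$ to a point $t$, and let $X_1,X_2$ be the values obtained. Continuing (\ref{eq_det}) in each variable separately, we get
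$$\det(X_j-\overline{X_l})=\theta(\bar t-t)/|\theta(t)|^2\ne0\qquad(j,l\in\{1,2\}).$$
In particular $\im X$ is invertible all along the paths. It is negative definite at their beginning, because $X'<0$ on the real axis. So $X_j=Q_j-iP_j$ with $Q_j,P_j$ real symmetric and $P_j>0$. Now
$$|\det(X_1-\overline{X_2})|\ge\det(P_1+P_2)\ge\sqrt{\det2P_1\,\det2P_2},$$
and the two ends are equal. Equality in the first inequality forces $Q_1=Q_2$, and in the second $P_1=P_2$. Thus $X$ is single-valued on $\Sigma\setminus E$. For $e\in v^\perp$ real and nonzero, $\la Xe,e\ra$ takes values in a half-plane, so the points of $E\cap\Sigma$ are removable.

Let $e\perp v$ be a unit vector, and let $K$ be the curvature of the plane spanned by $e$ and $v$. Since $X=t^{-1}\id-\frac t3R_v+O(t^2)$, we have $\phi:=\la Xe,e\ra^{-1}=t+\frac K3t^3+O(t^4)$. The function $\phi$ maps $\Sigma$ to the upper half-plane, so the Schwarz-Pick lemma gives
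$$\frac{|\phi'(iy)|}{\im\phi(iy)}\le\frac{2\kappa}{\sin2\kappa y},$$
where the right-hand side means $1/y$ if $\kappa=0$. As $y\to0$, the two sides are $\frac1y(1-\frac23Ky^2+\dots)$ and $\frac1y(1+\frac23\kappa^2y^2+\dots)$. Hence $K\ge-\kappa^2$. If $r_0$ were infinite, $M$ would be a noncompact Einstein manifold with $K_M\ge0$, hence flat.
\end{proof}

\subsection{Periodicity of the density}

On a compact harmonic manifold, $\theta$ is symmetric about the first conjugate radius (cf. \cite{Be,Sz}). We prove the same at the imaginary radius $ir_0$. Proposition \ref{prop_strip} serves to show that the complex focal sets are nondegenerate.

\begin{prop}\label{prop_period}
The density $\theta$ is a Laurent polynomial in $\ex^{\kappa r/2}$.
\end{prop}

\begin{proof}
Let $k\ge1$ be the order of the zero of $\theta$ at $ir_0$, and put $t_0=ir_0/2$. By Lemma \ref{lem_alg}, we can choose $v\in S_oM$ and $s>0$ such that $X$ extends holomorphically, and $\theta$ does not vanish, on a neighborhood $\mathcal U$ of the vertical segment $\{v\}\times[s-t_0,s+t_0]$. As $\det(-X')=\theta^{-2}$, formula (\ref{eq_metric}) defines a nondegenerate holomorphic metric on $\mathcal U$. It extends the metric of $M$ near $\gamma_v(s)$, and the segment is a geodesic.

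For complex unit vectors $w\in T\mathcal U$ close to $w_0=\dot\gamma_v(s)$, the geodesic $\gamma_w$ is defined for complex times near $[-t_0,t_0]$. We claim that the Jacobi tensor along $\gamma_w$ which vanishes at $-t_0$ with derivative $\id$ has {\em determinant $\theta(t+t_0)$, and corank $k$ at $t=t_0$}.

The corank is at most the vanishing order of the determinant, and having corank at least $k$ is a holomorphic condition. So, by the identity theorem, it suffices to treat real $w$. The determinant is then given by analytic continuation in $t$. Since $\theta(t_0)\ne0$, $X(w,\cdot)$ is holomorphic near $\pm t_0$, and the corank is that of $X(w,t_0)-X(w,-t_0)=2i\im X(w,t_0)$. Put $P(y)=-\im X(w,t_0-iy)$. By Proposition \ref{prop_strip} and Harnack's inequality, $P(y)\ge cy\,\id$ for small $y>0$, with $c>0$. So the eigenvalues of $P(y)$ which tend to $0$ are comparable to $y$. By (\ref{eq_det}), $\det P(y)$ vanishes to order $k$. This proves the claim.

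Let $x=\gamma_{w_0}(-t_0)$ and $z=\gamma_{w_0}(t_0)$. For complex unit vectors $u$ at $x$ close to $\dot\gamma_{w_0}(-t_0)$, the map $u\mapsto\gamma_u(ir_0)$ has constant rank $n-k$. Its image is a submanifold $F\ni z$ of codimension $k+1$. By the Gauss lemma, $u\mapsto\dot\gamma_u(ir_0)$ is an immersion into the unit normal bundle of $F$. Both have dimension $n$, so the image is open.

Let $\mathcal N=(T_zF)^\perp$. Compute the Jacobian of the normal exponential map of $F$ in a local linear trivialization of the normal bundle, and let $j$ be its restriction to $\mathcal N$; it is holomorphic near $0$. Since $\gamma_u(ir_0+\varepsilon)=\exp(\varepsilon\dot\gamma_u(ir_0))$, comparing Jacobians gives
$$\theta(ir_0+\varepsilon)=c(\eta)\,\varepsilon^k\,j(\varepsilon\eta),\qquad c(\eta)\ne0,$$
for all $\eta$ in a nonempty open subset of the unit quadric of $\mathcal N$. Hence $j(0)\ne0$, which means that $\mathcal N\cap T_zF=0$. So $\mathcal N$ is nondegenerate, of dimension at least $2$, and its unit quadric is irreducible.

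Furthermore, $j(\varepsilon\eta)/j(0)$ does not depend on $\eta$. Each homogeneous part of $j$ is thus constant on an open subset of the quadric, hence on all of it. As the quadric is invariant under $\eta\mapsto-\eta$, the odd parts vanish on it. Therefore $\theta(ir_0-\varepsilon)=(-1)^k\theta(ir_0+\varepsilon)$. With the parity of $\theta$, this shows that the exponential polynomial $\theta$ has period $4ir_0$.
\end{proof}

\subsection{A homogeneous limit}

The last step follows the principle that unique tangents are homogeneous at almost every point (cf. \cite{LD}).

\begin{proof}[Proof of Theorem \ref{thm_density}]
Put $\zeta=\ex^{-\kappa r/2}$. By Lemma \ref{lem_alg} and Proposition \ref{prop_period}, the metric (\ref{eq_metric}) is semialgebraic in $(v,\zeta)\in S_oM\times(0,1)$. So each scalar Weyl invariant $I$ is a bounded, continuous, semialgebraic function of $(v,\zeta)$.

The limit values of $I$ at a point $(v,0)$ form an interval. The graph of $I$ has dimension $n+1$, so its frontier has dimension at most $n$. Hence this interval is a single point for all $v$ outside a set of dimension less than $n$. We can therefore choose $v$ such that each of the countably many invariants has a limit at $(v,0)$.

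Let $x_j=\gamma_v(j)$. We have $0<-X'\le-(\theta'/\theta)'\,\id$, and the right-hand side tends to $0$ by Proposition \ref{prop_period}. By (\ref{eq_metric}), the balls of any fixed radius around $x_j$ shrink to $(v,0)$ in the coordinates $(v,\zeta)$. All the $\nabla^kR$ are bounded and the injectivity radius is infinite, so a subsequence of $(M,x_j)$ converges smoothly to a complete manifold $M_\infty$. This manifold is harmonic with density $\theta$, is diffeomorphic to $\R^N$, and has constant scalar Weyl invariants. It is not flat, since $\theta(ir_0)=0$. We conclude by (b) and (c) of \S1.

With the normalization of (c), $r_0=\pi/2$ if $q\ge1$ and $r_0=\pi$ if $q=0$. The curvature bounds then follow from Proposition \ref{prop_strip}.
\end{proof}

\section{Rigidity}

\begin{thm}\label{thm_rigidity}
If the limit $M_\infty$ of Theorem \ref{thm_density} is symmetric, then $M$ is isometric to $M_\infty$.
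\end{thm}

If $q=0$, then $K_M\ge-1$ and $\Ric=-n$, so $K_M=-1$. We may thus assume that $M_\infty$ is a complex, quaternionic or octonionic hyperbolic space, with $q=1,3,7$ respectively and $N\ge2(q+1)$. We shall show that its curvature tensor is isolated among those which can occur on $M$.

\subsection{The curvature identities}

Repeated tensor indices are summed, and norms are tensor norms. An algebraic curvature tensor $S$ on $\R^N$, with sectional curvatures $S(e,v,e,v)$, acts on skew-symmetric and on symmetric matrices respectively by
$$(\hat SA)_{ij}=S_{ijkl}A_{kl},\qquad(\mathring SA)_{ik}=S_{ijkl}A_{jl}.$$
By the Bianchi identity, the second formula gives $\frac12\hat SA$ when $A$ is skew-symmetric. Hence $\tr\hat S\hat V=\la S,V\ra$ and $\tr\mathring S\mathring V=\frac34\la S,V\ra$.

On a harmonic manifold with Einstein constant $\Lambda$, the functions $\tr R_v$ and $\tr R_v^2$ are constant on $SM$, and $R_{iabc}R_{jabc}$ is a constant multiple of $\delta_{ij}$. The averaged third Ledger identity and the Lichnerowicz formula read
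\begin{gather}
108\tr\hat R^3-32\tr\mathring R^3-27|\nabla R|^2=\text{constant},\nonumber\\
|\nabla R|^2=\tfrac32\tr\hat R^3+4\tr\mathring R^3-2\Lambda|R|^2 .\label{eq_lich}
\end{gather}
All this can be found in \cite{AS}, \S2.2, where the two cubic invariants used are $\tr\hat R^3$ and $\tr\mathring R^3+\frac18\tr\hat R^3$. Eliminating $|\nabla R|^2$, we see that $27\tr\hat R^3-56\tr\mathring R^3$ is constant.

These constants are the same for $M$ and $M_\infty$. Let $S_0$ be minus the curvature tensor of $M_\infty$. At each point of $M$, the tensor $S=-R$ then satisfies:
\begin{itemize}
\item[(C1)] $\tr S_v$, $\tr S_v^2$ and $S_{iabc}S_{jabc}$ are the same as for $S_0$;
\item[(C2)] $27\tr\hat S^3-56\tr\mathring S^3$ is the same as for $S_0$;
\item[(C3)] the sectional curvatures of $S$ are at most $4$.
\end{itemize}

Let us recall the form of $S_0$. Each unit vector $v$ lies in a unique complex, quaternionic or octonionic {\em line} $L$, of real dimension $q+1$. The Jacobi operator of $S_0$ at $v$ equals $4$ on $L\cap v^\perp$ and $1$ on $L^\perp$. Write $(\wedge^2A)_{ijkl}=A_{ik}A_{jl}-A_{il}A_{jk}$. Then
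\begin{align*}
S_0&=\wedge^2\id+\textstyle\sum_{a=1}^q(\wedge^2J_a+2J_a\otimes J_a)&&(q=1,3),\\
S_0&=3\wedge^2\id+\textstyle\sum_{a=1}^9\wedge^2P_a&&(q=7).
\end{align*}
Here the $J_a$ are the standard complex structures. The $P_a$ are nine anticommuting symmetric involutions of $\R^{16}$, and the octonionic lines are the eigenspaces of the involutions in their span.

Let $\Pi$ be the orthogonal projection onto the symmetric matrices which commute with the $J_a$ (if $q=1,3$), or onto the span of $\id$ and the $P_a$ (if $q=7$). The formulas above give, in all cases,
\begin{equation}\label{eq_ring}
\mathring S_0A=(\tr A)\id-4A+3(q+1)\Pi A .
\end{equation}
For $q=7$ one uses that $\sum P_aAP_a=(-1)^l(9-2l)A$ when $A$ is a product of $l$ distinct $P_a$. This also shows that $\hat S_0$ then has eigenvalues $0$ and $16$.

For $q=1,3$ we have $\hat S_0=2(q+1)\Pi'+2N\Pi''$. Here $\Pi'$ projects onto the skew-symmetric matrices commuting with the $J_a$, and $\Pi''$ onto the span of the $J_a$. The product $\Pi'\Pi''$ is $\Pi''$ if $q=1$, and $0$ if $q=3$. For a Ricci-flat curvature tensor $V$, the Bianchi identity gives $2(q+1)\tr\Pi'\hat V=N\tr\Pi''\hat V$. In all three cases we obtain
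\begin{equation}\label{eq_hat}
\tr\hat S_0^2\hat V=\tfrac23(2N+13-3q)\la S_0,V\ra\qquad(V\text{ Ricci-flat}).
\end{equation}

\subsection{Symmetric curvature tensors are isolated}

\begin{prop}\label{prop_isolated}
Every algebraic curvature tensor which satisfies (C1), (C2) and (C3), and is close enough to $S_0$, lies in the orbit $O(N)\cdot S_0$.
\end{prop}

\begin{proof}
Otherwise there are solutions $S_0+V$ with $V\ne0$ tending to $0$. After a rotation, $V$ is orthogonal to the orbit at $S_0$. Along a subsequence, $V/|V|$ tends to some $W$ with $|W|=1$. By (C1), $V$ and $W$ are Ricci-flat, and $\la S_0,V\ra=-\frac12|V|^2$.

{\em First order conditions.} By (C1), $\tr W_v=\tr(S_{0,v}W_v)=0$. So $W_v$ has zero trace on $L\cap v^\perp$, where it is nonpositive by (C3). All sectional curvatures of $W$ in $L$ therefore vanish, and
\begin{equation}\label{eq_lines}
W|_L=0\quad\text{for every line }L .
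\end{equation}
Next, the symmetric part of $(S_0)_{iabc}W_{jabc}$ vanishes by (C1), and its skew-symmetric part vanishes because $W$ is orthogonal to the orbit. For $q=1,3$, by the Bianchi identity, this means
\begin{equation}\label{eq_contr}
\textstyle\sum_aJ_a\,\hat W(J_a)=0 .
\end{equation}

{\em The second order condition.} Put $\alpha=\tr\hat S_0\hat W^2\ge0$ and $\beta=\tr\Pi\mathring W^2\ge0$. By (\ref{eq_ring}), $\mathring S_0^2=(3q-5)\mathring S_0+4(3q-1)$ on traceless matrices. Also $\mathring V(\id)=0$ and $\tr\mathring V=0$. So
$$\tr\mathring S_0^2\mathring V=-\tfrac38(3q-5)|V|^2,\qquad\tr\mathring S_0\mathring W^2=-3+3(q+1)\beta .$$
Together with (\ref{eq_hat}), this yields, for $S=S_0+V$,
\begin{align*}
\tr\hat S^3-\tr\hat S_0^3&=\bigl(3\alpha-(2N+13-3q)+o(1)\bigr)|V|^2,\\
\tr\mathring S^3-\tr\mathring S_0^3&=\bigl(9(q+1)(\beta-\tfrac38)+o(1)\bigr)|V|^2 .
\end{align*}
Condition (C2) therefore gives
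\begin{equation}\label{eq_key}
9\alpha=6(N+3-5q)+56(q+1)\beta .
\end{equation}
We show that this is impossible in each case.

For $q=1,3$, let $\Pi_{ij}$ be the orthogonal projection $\frac1{q+1}(1+\sum J_a\otimes J_a)$ acting on the slots $i,j$ of $4$-tensors, and let $\sigma_{ij}$ exchange these slots. Put $x=|\Pi_{12}W|^2=\tr\Pi'\hat W^2\le1$. Splitting $W$ into its symmetric and skew-symmetric parts in the slots $1,3$, we get
\begin{equation}\label{eq_13}
|\Pi_{13}W|^2=\beta+\tfrac x4,\qquad\la\sigma_{13}\Pi_{13}W,W\ra=\beta-\tfrac x4,\qquad\la\sigma_{13}W,W\ra=\tfrac12 .
\end{equation}

{\em The complex case.} By (\ref{eq_contr}), $\hat W(J_1)=0$, so $\alpha=4x$. After complexification, $\Pi_{ij}$ keeps the components in which the slots $i$ and $j$ have opposite types. If the slots $1$ and $2$ have opposite types, the type of slot $3$ is opposite to one of them. Hence $x\le|\Pi_{13}W|^2+|\Pi_{23}W|^2=2\beta+x/2$, that is $\beta\ge x/4$. As $N\ge4$, (\ref{eq_key}) gives $36x\ge12+28x$. This contradicts $x\le1$.

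{\em The quaternionic case.} Write $\R^N\otimes\C=E\otimes\C^2$, where the $J_a$ act on $\C^2$. The complexified lines are subspaces $E'\otimes\C^2$, where $E'$ runs through a Zariski dense set of planes of $E$. By (\ref{eq_lines}), $W$ vanishes on $E'\otimes\C^2$ for every plane $E'$.

Let the symmetric group permute the four factors $E$ only. The spaces $E'^{\otimes4}$ span the isotypic components of $E^{\otimes4}$ whose Young diagrams have at most two rows. So $W$ only has components of types $(2,1,1)$ and $(1,1,1,1)$. On these, the sum of the six transpositions acts by $-2$ and $-6$ respectively. The transposition of the factors $E$ in the slots $i,j$ is $\sigma_{ij}(1-2\Pi_{ij})$, because $\Pi_{ij}$ projects onto $\Lambda^2\C^2$. By (\ref{eq_13}) and the symmetries of $W$,
$$2(2x-1)+4\bigl(\tfrac12-2\beta+\tfrac x2\bigr)\le-2,\qquad\text{that is}\qquad8\beta\ge6x+2 .$$

Moreover, $W$ has no component of type $S^4\C^2$ under $Sp(1)$. Indeed, such a component is symmetric in the factors $\C^2$, so it has the type $(2,2)$ of curvature tensors in the factors $E$. Hence the tensor
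$$\textstyle\sum_aJ_a\otimes\hat W(J_a)\ \in\ S^2\C^2\otimes\bigl(S^2E\oplus(\Lambda^2E\otimes S^2\C^2)\bigr)$$
has no such component either. Composition of endomorphisms is injective on the remaining components, since the kernel of the product $\mathfrak{sl}_2\otimes\mathfrak{sl}_2\to\mathrm{End}\,\C^2$ is $S^4\C^2$. So (\ref{eq_contr}) gives $\hat W(J_a)=0$ for all $a$, and $\alpha=8x$. As $N\ge8$, (\ref{eq_key}) yields
$$72x\ge-24+224\beta\ge32+168x,$$
which is absurd.

{\em The octonionic case.} Here (\ref{eq_key}) reads $9\alpha=-96+448\beta$, so it suffices to prove $\beta=0$. Let $P$ be an involution in the span of the $P_a$, and let $L_\pm$ be its eigenspaces. Since $\mathring W(\id)=0$, we have $\mathring W(P)=\pm2\mathring W(\mathrm{pr}_{L_\pm})$. By (\ref{eq_lines}), both diagonal blocks of $\mathring W(P)$ vanish, so $\mathring W(P)$ anticommutes with $P$.

Put $Q_a=\mathring W(P_a)$. By polarization, the matrices $P_a+\varepsilon Q_a$ satisfy the Clifford relations modulo $\varepsilon^2$. So $P_a\mapsto Q_a$ defines a derivation of the Clifford algebra with values in $\mathrm{End}\,\R^{16}$. This algebra is semisimple, so the derivation is inner: $Q_a=[A,P_a]$ for some $A$. As $P_a$ and $Q_a$ are symmetric, we may take $A$ skew-symmetric. The orthogonality of $W$ to the orbit of $S_0$ in the direction $A$ now reads
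$$0=\textstyle\sum_a\la\mathring W(P_a),[A,P_a]\ra=\sum_a|Q_a|^2 .$$
Hence $\beta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_rigidity}]
Consider the closed set of points of $M$ at which $-R$, read in an orthonormal frame, lies in $O(N)\cdot S_0$. By Proposition \ref{prop_isolated} it is open, and it contains $x_j$ for $j$ large. So it is all of $M$. By (\ref{eq_lich}), $|\nabla R|^2$ then has the same value on $M$ as on $M_\infty$, namely $0$. Thus $M$ is a simply connected symmetric space with the curvature tensor of $M_\infty$.
\end{proof}

\subsection{Characterization of rank one symmetric spaces}

\begin{thm}\label{thm_main}
Let $M$ be a CH-manifold with $K_M\le-a^2<0$ and volume entropy $E$. The following conditions are equivalent:
\begin{enumerate}
\item[(i)] $\theta(u,r)/(\tau(u)\ex^{Er})\to1$ uniformly on $SM$ as $r\to\infty$, for some positive function $\tau$;
\item[(ii)] $M$ is asymptotically harmonic;
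\item[(iii)] $M$ is harmonic;
\item[(iv)] $M$ is a rank one symmetric space.
\end{enumerate}
\end{thm}

\begin{proof}
The equivalence of (i) and (ii) is Theorem 4.1 of \cite{CS}, and (iv) clearly implies (ii). By Theorem \ref{thm_harmonic}, (ii) implies (iii). Assume (iii). The limit $M_\infty$ of Theorem \ref{thm_density} inherits a negative upper bound on the curvature, so it is symmetric by (d) of \S1. Theorem \ref{thm_rigidity} gives (iv).
\end{proof}

\begin{cor}\label{cor_dim}
Suppose that all Damek-Ricci spaces of dimension $N$ are symmetric, as is the case for $N=6,8,9,10$. Then every complete, simply connected harmonic manifold of dimension $N$ is flat or a ROSS. The same holds for every asymptotically harmonic CH-manifold of dimension $N$.
\end{cor}

\begin{proof}
The compact case is Szab\'o's theorem \cite{Sz}. The rest follows from Theorems \ref{thm_harmonic}, \ref{thm_density} and \ref{thm_rigidity}.
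\end{proof}

\begin{rem}
In Theorem \ref{thm_main}, the implication from (ii) to (iv) fails if one only assumes that $M$ is nonflat with $K_M\le0$, as the nonsymmetric Damek-Ricci spaces show. Under that weaker assumption, Theorems \ref{thm_harmonic} and \ref{thm_density} still give, after rescaling, $E=n+q$ and $\tau\equiv2^{-n-q}$, with no hypothesis on $\nabla R$.
\end{rem}

\end{document}
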